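\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\rP}{\mathbb{P}}
\newcommand{\rE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The size of critical clusters]{The size distribution of critical percolation clusters in the mean-field regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For critical bond percolation on any transitive graph satisfying the triangle condition, we prove that the cluster of a vertex has exactly $n$ vertices with probability of order $n^{-3/2}$. The proof combines a Darboux--Wiener type lemma with a bound on the cluster-size generating function at complex arguments. It follows that the first-order asymptotics found by Hara and Slade in very high dimensions hold for spread-out percolation in every dimension $d>6$.
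\end{abstract}
\maketitle

\section{Introduction}
Let $G=(V,E)$ be an infinite, connected, locally finite, vertex-transitive graph, and let $\cC$ be the cluster of a fixed vertex $o$ in critical Bernoulli bond percolation on $G$. On a regular tree of degree at least three,
\begin{equation}\label{law}
\rP(|\cC|=n)\sim \mathrm{const}\cdot n^{-3/2}.
\end{equation}
The same law is predicted on $\mathbb Z^d$ for $d>6$. It is the statement that the critical exponent $\delta$ equals $2$, in its pointwise form (see Grimmett~\cite{Gr}).

A summed version is well understood. By the work of Barsky and Aizenman~\cite{BA}, the triangle condition of Aizenman and Newman~\cite{AN} implies that $\rP(|\cC|\ge n)$ has order $n^{-1/2}$. The condition holds for sufficiently spread-out models with $d>6$ \cite{HS90}, for the nearest-neighbour model with $d\ge11$ \cite{FH}, and on nonamenable hyperbolic graphs \cite{Hu19}. For spread-out models with $d>6$, Hara and Slade~\cite{HS1} found the asymptotics of $\rE\, z^{|\cC|}$ for real $z\uparrow1$. In \cite{HS2} they carried out a lace expansion with complex $z$ and proved \eqref{law}, but only for the nearest-neighbour model with $d$ far above $6$. They expected their conclusions to hold for all $d>6$. The $k$-point functions and super-Brownian limits of high-dimensional clusters have recently been studied by Blanc-Renaudie and Hutchcroft~\cite{BH}. As far as we know, \eqref{law} has remained open in the full range $d>6$, and neither an upper nor a lower pointwise bound of order $n^{-3/2}$ has been derived from the triangle condition.

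We prove both bounds on every transitive graph with mean-field exponents, and we prove \eqref{law} for spread-out models in all dimensions $d>6$. The obstacle is that $\rP(|\cC|=n)$ is not known to be monotone, so Karamata's theorem does not apply to it. Deligiannidis and Utev~\cite{DU} met the same obstacle for the variance of the self-intersections of a random walk. They removed it by bounding the generating function at complex arguments and applying a Darboux--Wiener type lemma, which extends a result of Flajolet and Odlyzko~\cite{FO}. We follow that plan.

The new ingredient is the complex bound itself, which uses no expansion. We explore the cluster while leaving certain edges undecided, so that independent Bernoulli terms of every scale appear in $|\cC|$. Extracting Bernoulli parts is a classical route to local limit theorems \cite{Mc}, and modifications of bounded size underlie the ratio limit theorems of Kesten~\cite{Ke} and Madras~\cite{Ma}. Here the modifications must have sizes ranging from $1$ to a small multiple of $n$.

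The results are stated in Section~2. Section~3 contains the upper bounds and the exact asymptotics, and Section~4 the lower bound.

\section{Main results}
Write $p=p_c(G)$ and $\rP=\rP_p$. We assume throughout that there are constants $c,C>0$ such that
\begin{equation}\label{MF}
cn^{-1/2}\le\rP(|\cC|\ge n)\le Cn^{-1/2},\qquad \rE_{p-\eps}|\cC|\le C/\eps,
\end{equation}
for all $n\ge1$ and $0<\eps\le p$. In particular $p<1$ and $\cC$ is a.s.\ finite. These bounds follow from the triangle condition
$$\sum_{x,y\in V}\rP(o\leftrightarrow x)\rP(x\leftrightarrow y)\rP(y\leftrightarrow o)<\infty;$$
see \cite{AN,BA}, and \cite{Hu20,Hu22} for general transitive graphs.

For $k\ge0$ and $\mathbf x=(x_1,\dots,x_k)\in V^k$ put
$$\tau_n(\mathbf x)=\rP(|\cC|=n,\ x_1,\dots,x_k\in\cC),\qquad \Delta\tau_n=\tau_n-\tau_{n-1},$$
with $\tau_n=0$ for $n\le0$. When $k=0$ this is just $\rP(|\cC|=n)$.

\begin{theorem}\label{smooth}
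Assume \eqref{MF}. For all $j,k\ge0$ there is a constant $C_{j,k}$ such that
$$\sum_{\mathbf x\in V^k}|\Delta^j\tau_n(\mathbf x)|\le C_{j,k}\,n^{k-j-3/2},\qquad n\ge1.$$
\end{theorem}

The spread-out model is the graph on $\mathbb Z^d$ in which $x\ne y$ are adjacent when $\|x-y\|_\infty\le L$. Let $\hat\tau_n(\xi)=\sum_x\tau_n(x)\re^{\ri\xi\cdot x}$. For $d>6$ and $L\ge L_0(d)$, Hara and Slade \cite[Theorem~1.1]{HS1} proved that there are $A,B>0$ with
\begin{equation}\label{HS}
\sum_{n\ge1}\hat\tau_n(\xi)\re^{-hn}\sim\frac{A}{B^2|\xi|^2+2^{3/2}h^{1/2}}
\end{equation}
as $(h,\xi)\to(0,0)$ with $h>0$.

\begin{theorem}\label{exact}
(i) If \eqref{MF} holds and $\rP(|\cC|\ge n)\sim A'n^{-1/2}$, then $\rP(|\cC|=n)\sim\frac12A'n^{-3/2}$.

(ii) For the spread-out model with $d>6$ and $L$ sufficiently large,
$$\rP(|\cC|=n)\sim\frac{A}{\sqrt{8\pi}}\,n^{-3/2},$$
and for every $\xi\in\mathbb R^d$,
$$\frac{\hat\tau_n(\xi B^{-1}n^{-1/4})}{\hat\tau_n(0)}\longrightarrow\int_0^\infty t\,\re^{-t^2/2-t|\xi|^2/2}\rd t .$$
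\end{theorem}
The last integral is the two-point function of integrated super-Brownian excursion. The order of $\rP(|\cC|=n)$ can be found without any exact asymptotics.

\begin{theorem}\label{order}
Assume \eqref{MF}. There are $c,C>0$ such that
$$cn^{-3/2}\le\rP(|\cC|=n)\le Cn^{-3/2},\qquad n\ge1.$$
In particular this holds on $\mathbb Z^d$ for $d\ge11$, and on every transitive graph satisfying the triangle condition.
\end{theorem}

\begin{remark}
Let $\nu_n$ be the law of $k$ independent uniform points of $\cC$, given $|\cC|=n$. Theorems~\ref{smooth} and \ref{order} show that $\nu_m$ and $\nu_n$ are within $C_k|\log(m/n)|$ in total variation. Limit theorems for sampled points therefore pass from conditioning on a narrow range of sizes to conditioning on the exact size. Unlike \cite{HS2}, we obtain no error rate in \eqref{law}, and we do not identify the limit of the three-point function.
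\end{remark}

\section{Proofs of Theorems~\ref{smooth} and \ref{exact}}
To bound $\rE\,z^{|\cC|}$ at $z=|z|\re^{\ri\theta}$ we need cancellation. It is available if $|\cC|$ is, conditionally, a constant plus many independent terms, each equal to $0$ or to a number of order $1/|\theta|$. Such terms come from finite open clusters that touch $\cC$ along a few undecided edges. The argument rests on a dichotomy. At each step of an exploration, either such clusters are easy to find, or the exploration is about to shrink.

We write $\kappa$ for the degree of $G$. Constants $c,C$ may change from line to line.

\subsection{A Darboux--Wiener type lemma}
The following is the argument of \cite[Lemma~3.1]{DU}, which uses its hypothesis on one circle only.

\begin{lemma}\label{DW}
Let $g(z)=\sum_m a_mz^m$ be analytic in $|z|<1$, with values in a Banach space. Let $\gamma>1$ and $n\ge2$. If $\|g(z)\|\le H|1-z|^{-\gamma}$ on $|z|=1-1/n$, then $\|a_n\|\le C(\gamma)Hn^{\gamma-1}$.
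\end{lemma}
\begin{proof}
For $z=(1-1/n)\re^{\ri\theta}$ with $|\theta|\le\pi$, we have $|z|^{-n}\le4$, and $|1-z|$ is comparable to $n^{-1}+|\theta|$. Cauchy's formula gives $\|a_n\|\le CH\int_0^\pi(n^{-1}+\theta)^{-\gamma}\rd\theta$.
\end{proof}

We shall apply it to $g_{\mathbf x}(z)=\sum_m\tau_m(\mathbf x)z^m$, using the following estimate.

\begin{proposition}\label{complex}
For $k\ge1$, $n\ge2$ and $|z|=1-1/n$,
$$\sum_{\mathbf x\in V^k}|g_{\mathbf x}(z)|\le C_k\,n^{k-1/2}\,(n|1-z|)^{-(2k-1)/4}.$$
\end{proposition}

\subsection{An exploration with undecided edges}
Give the edges independent uniform labels in $[0,1]$, and call an edge open if its label is at most $p$. A \emph{scale} is a number $s$ for which $\eps=s^{-1/2}<\min(p,1-p)$. At scale $s$ an edge has one of three types. It is \emph{firm} if its label is at most $p-\eps$, \emph{loose} if its label lies in $(p-\eps,p+\eps]$, and \emph{void} otherwise. Whether a loose edge is open is a fair coin toss, which we call its \emph{coin}.

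Our exploration inspects one label at a time, learning its type or its coin. Given the history, the labels are thus independent, and each is uniform on the interval in which it is known to lie. Probabilities below are conditional on the current history unless the context says otherwise.

\subsubsection*{States}
Fix an integer $M\ge\kappa$, to be chosen later. The exploration maintains a finite set $D\ni o$ of discovered vertices, with complement $U$. A vertex is \emph{reached} if it is joined to $o$ by edges known to be open. The following will hold between moves.
\begin{enumerate}[(a)]
\item Nothing is known about the edges of the induced graph $G[U]$.
\item Each edge from $D$ to $U$ is either known to be closed, or \emph{pending}, which means known to be loose with its coin unseen. The \emph{end} of a pending edge is its endpoint in $U$. The edge is \emph{live} if its other endpoint is reached.
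\item The set $D\setminus\{o\}$ contains a family of disjoint \emph{switches}. A switch is a set connected by edges known to be open. All edges leaving it are known to be closed, except for at least one and at most $M$ \emph{levers}. A lever joins the switch to a reached vertex, and its coin is unseen.
\item Apart from the levers, every edge inside $D$ is known to be open or known to be closed.
\end{enumerate}
The coins of levers are never inspected. A switch is \emph{on} if one of its levers is open. Let $\cC_0$ be the cluster of $o$ when all levers are closed. Then $\cC$ is the disjoint union of $\cC_0$ and the switches that are on. Given the history and all other labels, the switches are on independently, with probabilities in $[1/2,1-2^{-M}]$. If no edge is live, then $\cC\subset D$, and we call the exploration \emph{exhausted}.

\subsubsection*{Moves}
For $y\in U$, let $K(y)$ be the open cluster of $y$ in $G[U]$. Let $P(y)\subset K(y)$ be its cluster of firm edges in $G[U]$, called its \emph{piece}.

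To \emph{add the piece at $y$}, we examine the types of all edges of $G[U]$ touching $P(y)$ and move $P(y)$ into $D$. The loose edges from $P(y)$ to the rest of $U$ become pending. An instruction to add a piece at an already discovered vertex is ignored. Each move will consist of adding some pieces. At the end of a move we restore (d), by looking at the coins of the loose edges inside $D$ that are not levers.

One such move is a \emph{search from $y$ with threshold $m$}. First add the piece at $y$. Then, as long as at most $m$ vertices have been added and some edge made pending in this search is still pending, look at its coin, and add the piece at its end if it is open. If $|K(y)|\le m$, the search adds exactly $K(y)$ and leaves no new pending edges. Otherwise we call it \emph{truncated}. In both cases the set added is connected by open edges, and the search itself does not use the coins of older pending edges.

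\subsubsection*{Elementary bounds}
The size of $K(y)$ is stochastically dominated by $|\cC|$ at $p$, and that of $P(y)$ by $|\cC|$ at $p-\eps$. We use \eqref{MF} and the tree-graph inequality $\rE_{p'}|\cC|^q\le C_q(\rE_{p'}|\cC|)^{2q-1}$ of \cite{AN}. For integers $q\ge1$ and real $m\ge1$ they give
\begin{equation}\label{mom}
\rE(|K(y)|\wedge m)^q\le C_qm^{q-1/2},\qquad \rE|P(y)|^q\le C_qs^{q-1/2}.
\end{equation}
Exploring clusters one after another shows that the size of a union of $r$ clusters $K(y)$ is dominated by a sum of $r$ independent copies of $|\cC|$. Also, each edge of $G[U]$ is loose with probability $2\eps$ when first examined. Along any predictably chosen sequence of examinations, the number of loose edges is therefore binomial.

Suppose that $W_1,\dots,W_r\ge0$ are revealed in turn, with conditional $l$-th moments at most $C_ls^{l-1/2}$ for every $l\ge1$. Then
\begin{equation}\label{sum}
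\rE\Big(\sum_{i\le r}W_i\Big)^q\le C_q'\,r(r+\sqrt s)^{q-1}s^{q/2}.
\end{equation}
Indeed, the expanded power has $O(r^l)$ terms with exactly $l$ distinct indices, each with expectation $O(s^{q-l/2})$.

Finally, the number $W$ of vertices added by a search with threshold $Ms$ satisfies
\begin{equation}\label{search}
\rE W^q\le C_{q,M}\,s^{q-1/2}.
\end{equation}
To see this, note that either $W\le|K(y)|\wedge2Ms$, or $W$ is at most twice the size of the last piece. Every piece after the first is added through a loose edge that is among the first $\kappa Ms$ edges examined, and at most $\kappa|K(y)|$ edges are examined in all. By Wald's identity the expected number of pieces is at most $1+2\eps\kappa\,\rE(|K(y)|\wedge Ms)\le C_M$. Now \eqref{search} follows from \eqref{mom}.

\subsection{Producing switches at one scale}
A \emph{stage} has large parameters $s$ and $\Lambda$. It starts from a state at a smaller scale with at most $R=\Lambda\sqrt s$ pending edges. Its first move is a \emph{refinement}: examine the type at scale $s$ of each pending edge, and add the pieces at the ends of those that are firm. This gives a state at scale $s$.

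The stage then proceeds in rounds. At the start of a round we \emph{list} all live edges, and stop if there are none. An edge stays on the list as long as it is pending. Call a listed edge with end $y$ \emph{good} if
\begin{itemize}
\item $s/M\le|K(y)|\le Ms$, and
\item the pending edges ending in $K(y)$ are all listed and number at most $M$.
\end{itemize}
This is an event concerning the unexamined labels in $G[U]$. A round has two parts.

\emph{Probing.} While some listed edge has conditional probability at least $M^{-2}s^{-1/2}$ of being good, take the first such edge in a fixed ordering, and search from its end $y$ with threshold $Ms$. We call this move a probe. If the edge was good, declare $K(y)$ a switch, with the listed edges ending in it as levers. The stage stops as soon as it has made $\lceil\Lambda^{1/2}\rceil$ switches.

\emph{Expansion.} When no such edge remains, look at the coins of all listed edges, and add the pieces at the ends of the open ones.

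Each probe shortens the list, and each round uses up an edge at a vertex of the finite set $\cC$. So the stage ends a.s., either exhausted or with its full number of switches.

The next lemma is the dichotomy: when probing has become unpromising, expansion is strongly subcritical.

\begin{lemma}\label{expansion}
Let $s\ge M$. Suppose that just before an expansion at most $r$ edges are listed and at most $T$ other edges are pending. The number $Y$ of loose edges of $G[U]$ found in the expansion satisfies
$$\rE Y\le C(M^{-1/4}r+M^{1/2}T),\qquad \rE Y^q\le C_q\,r(r+\sqrt s)^{q-1},$$
where the constants do not depend on $M$.
\end{lemma}
\begin{proof}
Let $W$ be the number of vertices added. For a pending edge $e$ write $P_e$ and $K_e$ for the piece and the cluster of its end. Each added piece is $P_e$ for some listed $e$, and falls in at least one of five classes. We bound the expected total size of each class using \eqref{mom}.
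\begin{enumerate}[1.]
\item $|P_e|<s/M$. These contribute at most $Cr\sqrt{s/M}$.
\item $|K_e|>Ms$. By Cauchy--Schwarz these contribute at most $Crs^{3/4}(Ms)^{-1/4}$.
\item $|K_e|\le Ms$, and an unlisted pending edge ends in $K_e$. Summing the sizes of the clusters over the unlisted edges gives at most $CT\sqrt{Ms}$.
\item $|K_e|\le Ms$, and more than $M$ listed edges end in $K_e$. Summing over the listed edges counts each such cluster more than $M$ times. These therefore contribute at most $M^{-1}Cr\sqrt{Ms}$.
\item $e$ is good. Since probing has stopped, these contribute at most $r\cdot Ms\cdot M^{-2}s^{-1/2}$.
\end{enumerate}
Hence $\rE W\le C\sqrt s\,(M^{-1/4}r+M^{1/2}T)$.

The added pieces depend only on the coins of the listed edges and on the set of firm edges. Given these, $Y$ is dominated by a binomial variable with $\kappa W$ trials and success probability $2\eps/(1-p+\eps)$. Thus $\rE Y\le C\eps\rE W$ and $\rE Y^q\le C_q\rE[\eps W+(\eps W)^q]$. Since $W$ is a sum of at most $r$ piece sizes, \eqref{sum} gives the second bound.
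\end{proof}

\begin{lemma}\label{stage}
For every integer $a\ge5$ one can choose $M$ so that the following holds for all sufficiently large $s$ and $\Lambda$. With probability at least $1-C\Lambda^{-a}$, uniformly in the starting state, the stage adds at most $s\Lambda^4$ vertices and leaves at most $R\Lambda^{3/64}$ pending edges.
\end{lemma}
\begin{proof}
Put $b=1/64$, $q=128(a+2)$ and $T_0=R\Lambda^b$. Let $T$ be $R$ plus the number of loose edges of $G[U]$ found so far in the refinement and the probes. Let $Y_i$ be the number found in the $i$-th expansion, with $Y_0=0$.

An edge left pending by the expansion that found it is live, so it is listed and used up in the next round. Consequently, up to the expansion of round $i$, at most $T$ pending edges are unlisted and at most $T+Y_{i-1}$ edges are pending in all.

We interrupt the stage after the first move that violates one of these conditions:
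\begin{enumerate}[(i)]
\item fewer than $R$ probes have been made;
\item $T\le T_0$;
\item $Y_i\le T_0\Lambda^b$ for all $i$;
\item $T+\sum_iY_i\le\sqrt s\,\Lambda^3$.
\end{enumerate}
We show that an interruption has probability $O(\Lambda^{-a})$.

\smallskip\noindent\emph{Condition} (i). Each probe makes a switch with conditional probability at least $M^{-2}s^{-1/2}$. The probability that $\lceil R\rceil-1$ probes make fewer than $\lceil\Lambda^{1/2}\rceil$ switches is at most $\re^{-c\Lambda}$.

\smallskip\noindent\emph{Condition} (ii). The refinement adds at most $R$ pieces, and there are at most $\lceil R\rceil$ probes. By \eqref{sum}, \eqref{search} and Markov's inequality, together they add at most $R\sqrt s\,\Lambda^{b/2}$ vertices, except with probability $O(\Lambda^{-bq/2})$. The number of loose edges among the first $\kappa R\sqrt s\,\Lambda^{b/2}$ edges they examine is binomial, with mean at most $2\kappa R\Lambda^{b/2}$. It exceeds $T_0/2$ with probability at most $\re^{-\Lambda}$.

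\smallskip\noindent\emph{Condition} (iii). Let $r_i$ be the length of the list at the start of round $i$. Set $r_i=Y_i=0$ if the $i$-th expansion does not take place. Condition on the history just before this expansion.

If $r_i\ge MT_0$, then $r_i\le2Y_{i-1}$ and $r_i\ge\sqrt s$. Lemma~\ref{expansion} gives $\rE Y_i\le CM^{-1/4}r_i$, and hence
$$\rE Y_i^q\le(\rE Y_i)^{1/2}(\rE Y_i^{2q-1})^{1/2}\le C_qM^{-1/8}r_i^q\le\tfrac12Y_{i-1}^q .$$
The last inequality is ensured by taking $M$ large, and this fixes $M$. If $r_i<MT_0$, the same lemma gives $\rE Y_i^q\le Cr_iT_0^{q-1}$.

Each edge is listed at most once, so $\sum_ir_i\le\sqrt s\,\Lambda^3$ by (iv). Taking expectations and summing over $i$,
$$\sum_i\rE Y_i^q\le CT_0^{q-1}\sqrt s\,\Lambda^3\le CT_0^q\Lambda^2 .$$
So (iii) is violated with probability $O(\Lambda^{2-bq})$.

\smallskip\noindent\emph{Condition} (iv). At the start of any round before the interruption, at most $R'=2R\Lambda^{2b}$ edges are pending. The set $\cC\setminus D$ lies in the union of the clusters $K(y)$ of their ends. By \eqref{mom} this union has more than $w$ vertices with probability at most $CR'/\sqrt w$, which is at most $1/4$ if $w$ is a large multiple of $R'^2$. When the union is explored, the first $\kappa w$ edges examined include more than $h=8\kappa\eps w$ loose ones with probability at most $1/4$.

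Expansions add only vertices of $\cC$. Hence, with conditional probability at least $1/2$, all future expansions together find at most $h$ loose edges. Under (iii) a single expansion finds at most $R'\le h$ of them. Apply the bound again each time $\sum Y_i$ has grown by more than $h$. This shows that $\sum Y_i$ exceeds $2hl$, with (i)--(iii) intact, with probability at most $2^{-l}$. Since $h=C\sqrt s\,\Lambda^{2+4b}$, we may take $l=\lceil\Lambda^{1/2}\rceil$, and then $T_0+2hl\le\sqrt s\,\Lambda^3$.

\smallskip
If there is no interruption, at most $T_0+T_0\Lambda^b\le R\Lambda^{3b}$ edges are left pending. Each piece is added at the end of a different edge counted in (iv), so there are at most $\sqrt s\,\Lambda^3$ pieces. By \eqref{sum}, the first $\sqrt s\,\Lambda^3$ pieces have total size greater than $s\Lambda^4$ with probability $O(\Lambda^{-q})$.
\end{proof}

Frequencies $\theta$ of order one require switches of size one. These are easier to make.

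\begin{lemma}\label{first}
Let $\Lambda$ be large. There is an exploration at a fixed scale, started with no information, which ends either exhausted or with $\lceil\Lambda^{1/2}\rceil$ one-vertex switches. With probability at least $1-C\Lambda^{-a}$ it discovers at most $\Lambda$ vertices.
\end{lemma}
\begin{proof}
Take $\eps=\frac12\min(p,1-p)$ and add the piece at $o$. At each step choose a live edge and add the piece at its end $y$. If all edges of $G[U]$ at $y$ were void, look at the coins of the pending edges into $y$ that were not live. If these are all closed, declare $\{y\}$ a switch, with the live edges into $y$ as levers. Then restore (d).

Each step makes a switch with conditional probability at least $(1-p-\eps)^\kappa2^{-\kappa}$. So there are at most $\Lambda^{3/4}$ steps, except with probability $\exp(-c\Lambda^{3/4})$. Now apply \eqref{sum} with $q=4a$.
\end{proof}

\subsection{Proof of Theorem~\ref{smooth}}
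\subsubsection*{Passing through all scales}
Fix $a\ge5$ and the corresponding $M$. Given $n$, put
$$\Lambda_0=n^{1/8},\qquad\Lambda_{j+1}=\Lambda_j^{63/64},\qquad s_j=n\Lambda_j^{-8},\qquad R_j=\Lambda_j\sqrt{s_j}.$$
Then $s_0=1$, $s_{j+1}=s_j\Lambda_j^{1/8}$ and $R_{j+1}=R_j\Lambda_j^{3/64}$. Let $\Lambda_*$ be any sufficiently large constant. We only run stages with $\Lambda_j\ge\Lambda_*$, and for these $\Lambda_j\ge2\Lambda_{j+1}$.

Stage $0$ is the exploration of Lemma~\ref{first} with $\Lambda=\Lambda_0$. For $j\ge1$, stage $j$ has parameters $s_j,\Lambda_j$. Call stage $j$ \emph{complete} if it makes its full number of switches, adds at most $s_j\Lambda_j^4=n\Lambda_j^{-4}$ vertices, and leaves at most $R_{j+1}$ pending edges. Stage $j$ is run only on the event $\cG_j$ that all earlier stages were complete.

On $\cG_{j+1}$, at least half of the switches of stage $j$ are on with conditional probability at least $1/2$. In that case $|\cC|\ge\Lambda_j^{1/2}s_j/(2M)\ge s_{j+1}$. By \eqref{MF},
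\begin{equation}\label{Gj}
\rP(\cG_j)\le Cs_j^{-1/2}=Cn^{-1/2}\Lambda_j^4,
\end{equation}
which is also trivially true for $j=0$.

Suppose that stage $i\le j$ is the first incomplete one. Either it breaks the size bounds of Lemma~\ref{stage} or \ref{first}, or it ends exhausted with $|\cC|\le\sum_{l\le i}n\Lambda_l^{-4}\le2n\Lambda_j^{-4}$. Therefore
\begin{equation}\label{fail}
\rP\big(\cG_{j+1}^c,\ |\cC|>2n\Lambda_j^{-4}\big)\le C\sum_{i\le j}\rP(\cG_i)\Lambda_i^{-a}\le Cn^{-1/2}\Lambda_j^{4-a}.
\end{equation}
The constants in \eqref{Gj} and \eqref{fail} do not depend on $\Lambda_*$.

\subsubsection*{Cancellation}
Let $|\theta|\le\pi$ and $n|\theta|>\pi\Lambda_*^8$. Let $j=j(\theta)$ be the smallest $j\ge0$ with $M|\theta|s_{j+1}>1$. Then $n|\theta|\le\pi\Lambda_j^8$, so $\Lambda_j>\Lambda_*$. A switch of stage $j$ has a size $m\le n$ satisfying
$$M^{-2}\Lambda_j^{-1/8}\le|\theta|m\le\pi .$$
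Let $\alpha\in[1/2,1-2^{-M}]$ be the probability that it is on. For $z=\varrho\re^{\ri\theta}$ with $1-1/n\le\varrho\le1$, we have $\varrho^m\ge1/4$ and
$$|1-\alpha+\alpha z^m|^2=(1-\alpha+\alpha\varrho^m)^2-2\alpha(1-\alpha)\varrho^m(1-\cos m\theta).$$
Hence
\begin{equation}\label{cancel}
|1-\alpha+\alpha z^m|\le(1-c\Lambda_j^{-1/4})(1-\alpha+\alpha\varrho^m).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{complex}]
Take $a=4k+2$ and $\varrho=1-1/n$. By \eqref{MF},
$$\sum_{\mathbf x}g_{\mathbf x}(\varrho)=\rE\big[|\cC|^k\varrho^{|\cC|}\big]\le Cn^{k-1/2}.$$
This proves the claim when $n|\theta|\le\pi\Lambda_*^8$. Otherwise let $j=j(\theta)$ and run the stages up to $j$.

On $\cG_{j+1}$, condition on the history and on everything except the coins of the levers of stage $j$. The event $\{x_1,\dots,x_k\in\cC\}$ is then either impossible, or says that a given set of at most $k$ switches is on. Apply \eqref{cancel} to the remaining switches, of which there are at least $\Lambda_j^{1/2}-k$. This gives
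$$\sum_{\mathbf x}\Big|\rE\big[z^{|\cC|};\ x_1,\dots,x_k\in\cC,\ \cG_{j+1}\big]\Big|\le C\re^{-c\Lambda_j^{1/4}}n^{k-1/2}.$$
Off $\cG_{j+1}$ we use absolute values. Since $m^k\varrho^m\le Cn^k$ for all $m$, \eqref{MF} and \eqref{fail} give
$$\rE\big[|\cC|^k\varrho^{|\cC|};\cG_{j+1}^c\big]\le C(n\Lambda_j^{-4})^{k-1/2}+Cn^{k-1/2}\Lambda_j^{4-a}\le Cn^{k-1/2}\Lambda_j^{2-4k}.$$
The proposition follows because $n|1-z|\le C\Lambda_j^8$.
\end{proof}

\subsubsection*{Extracting coefficients}
Let now $j$ denote the order of the difference in Theorem~\ref{smooth}. If $k\ge2j+3$, then $\gamma=(2k-1)/4-j>1$. The $\ell^1(V^k)$-valued function $(1-z)^jg_{\mathbf x}(z)$ has coefficients $\Delta^j\tau_m(\mathbf x)$. By Proposition~\ref{complex} it satisfies the hypothesis of Lemma~\ref{DW} with $H=Cn^{k-1/2-\gamma-j}$. This gives the bound $Cn^{k-j-3/2}$.

For smaller $k$, choose $l$ with $k+l\ge2j+3$ and write
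$$\tau_n(\mathbf x)=n^{-l}\sum_{\mathbf y\in V^l}\tau_n(\mathbf x,\mathbf y).$$
The result follows from the Leibniz rule for differences and $\Delta^i(n^{-l})=O(n^{-l-i})$. \qed

\subsection{Proof of Theorem~\ref{exact}}
For (i) put $f_n(t)=n^{3/2}\rP(|\cC|=\lceil tn\rceil)$, $t>0$. By Theorem~\ref{smooth} with $k=0$ and $j=0,1$, we have $f_n(t)\le Ct^{-3/2}$, and every subsequence has a further subsequence converging locally uniformly to a continuous function $f$. The tail assumption gives $\int_t^\infty f=A't^{-1/2}$ for all $t>0$. Hence $f(1)=A'/2$.

For (ii), \eqref{MF} holds by \cite{HS90}. Fix $\xi$ and put
$$f_n(t)=\sqrt n\,\hat\tau_{\lceil tn\rceil}(\xi B^{-1}n^{-1/4}).$$
Theorem~\ref{smooth} with $k=1$ gives $|f_n(t)|\le Ct^{-1/2}$ and the same compactness. By \eqref{HS} and dominated convergence, any limit $f$ satisfies
$$\int_0^\infty f(t)\re^{-ht}\rd t=\frac{A}{|\xi|^2+2^{3/2}\sqrt h}=\frac A2\int_0^\infty\re^{-u|\xi|^2/2-u\sqrt{2h}}\rd u$$
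for all $h>0$. The function $\re^{-u\sqrt{2h}}$ is the Laplace transform of $u(2\pi t^3)^{-1/2}\re^{-u^2/2t}$. By uniqueness of Laplace transforms,
$$\lim_{n\to\infty}f_n(1)=\frac{A}{\sqrt{8\pi}}\int_0^\infty u\,\re^{-u^2/2-u|\xi|^2/2}\rd u .$$
Both claims follow, since $\hat\tau_n(0)=n\rP(|\cC|=n)$. \qed

\section{Proof of Theorem~\ref{order}}
The upper bound is part of Theorem~\ref{smooth}. For the lower bound we may assume that $n$ is large, as every size has positive probability. We show that the switches can produce each value in an interval of length proportional to $n$. We then show that the rest of the cluster can be made to stop in the matching interval.

Fix $a=5$. In this section $c$ and $C$ do not depend on $\Lambda_*$, while $c_*$ and $C_*$ may. Let $j_*$ be the first index with $\Lambda_{j_*}<\Lambda_*$, and write $\Lambda=\Lambda_{j_*}\ge\Lambda_*^{1/2}$ and $\cG=\cG_{j_*}$. Let $\cH$ be the history after all stages $j<j_*$.

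On $\cG$ we have $|D|\le2n\Lambda^{-4}\le n/8$, and at most $R=\sqrt n\,\Lambda^{-3}$ edges are pending. Write $|\cC|=|\cC_0|+X$, where $X\le n/8$ is the total size of the switches that are on. Given $\cH$, the two terms are independent. If $\Lambda_*$ is large, then \eqref{Gj}, \eqref{fail} and the lower bound in \eqref{MF} give
\begin{equation}\label{G}
\rP(\cG)\le C\Lambda^4n^{-1/2},\qquad\rP(\cG,\ |\cC_0|\ge n)\ge\rP(\cG,\ |\cC|\ge2n)\ge cn^{-1/2}.
\end{equation}

\subsection{Auxiliary results}
\begin{lemma}\label{flat}
There is $\beta=\beta(\Lambda_*)\in(0,1/8]$ with the following property. On $\cG$ there is an $\cH$-measurable integer $t\in[7n/8,n]$ such that $\rP(X=n-m\mid\cH)\ge2/n$ for all integers $m\in[t,t+\beta n]$.
\end{lemma}
\begin{proof}
If $n|\theta|>\pi\Lambda_*^8$, then $j(\theta)<j_*$. So \eqref{cancel} with $\varrho=1$ gives
$$|\rE[\re^{\ri\theta X}\mid\cH]|\le\exp(-c(n|\theta|)^{1/32}).$$
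By Fourier inversion, the conditional probabilities of two consecutive values of $X$ differ by at most $C_*n^{-2}$. Some value $m_0\in[0,n/8]$ has conditional probability at least $4/n$. Take $t=n-m_0$ and $\beta=\min(1/8,2/C_*)$.
\end{proof}

\begin{lemma}\label{land}
On $\cG$,
$$\rP\big(t\le|\cC_0|\le t+\beta n\mid\cH\big)\ge c_*\Big(\rP\big(|\cC_0|\ge n\mid\cH\big)-C\Lambda^{-9/2}\Big).$$
\end{lemma}
\begin{proof}
Continue the exploration at scale $s=\delta n$, where $\delta<1$ is chosen below. The old pending edges keep their coins and are not refined.

In a first phase, take the old pending edges in turn, live or not. Search from the end of each, if still undiscovered, with threshold $m=n\Lambda^{-3/2}$. In a second phase, look at the coins of live edges one at a time, adding the piece at the end of each open one. Stop when at least $t$ vertices are reached or no edge is live.

We exclude four events.
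\begin{enumerate}[1.]
\item Two searches are truncated. This has probability at most $(CR/\sqrt m)^2=C^2\Lambda^{-9/2}$.
\item The untruncated searches add more than $n/8$ vertices. By \eqref{mom} and a second moment bound, this has probability at most $C(Rm^{3/2}+R^2m)/n^2\le C\Lambda^{-9/2}$.
\item More than $8\kappa\eps n$ of the first $2\kappa n$ edges examined in $G[U]$ are loose. This has probability at most $\re^{-c\sqrt n}$.
\item One of the first $9\kappa\eps n$ pieces has more than $\beta n/2$ vertices. By \eqref{mom} this has probability at most $C\eps n\,s^{3/2}(\beta n)^{-2}=C\delta\beta^{-2}$. We choose $\delta=\beta^2\Lambda_*^{-9/2}$.
\end{enumerate}
Their total probability is at most $C\Lambda^{-9/2}$. Suppose that none of them occurs and that $|\cC_0|\ge n$.

As long as at most $2n$ vertices have been added, the next piece has index at most $R+8\kappa\eps n\le9\kappa\eps n$, so it has at most $\beta n/2$ vertices. It follows by induction over the pieces that the first phase ends with
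$$|D|\le n/4+m+\beta n/2\le n/2 .$$
At that point every old pending edge lies inside $D$. All edges now pending issue from the set added by the one truncated search, which is connected by open edges. They are therefore all live, since otherwise none would be live and $\cC_0$ would lie in $D$.

From then on, no unreached vertex of $D$ has a pending edge. Each step of the second phase thus enlarges the reached set by at most the piece just added. The induction continues, and fewer than $2n$ vertices are added in all. The phase ends with between $t$ and $t+\beta n/2$ reached vertices, and with $r\le8\kappa\sqrt{n/\delta}$ pending edges, all live.

Given any history of this kind, the number of further vertices of $\cC_0$ is dominated by a sum of $r$ independent copies of $|\cC|$. Let $w=\delta'n$, with $\delta'$ small in terms of $\beta$ and $\delta$. All copies are at most $w$ with probability at least $(1-C/\sqrt w)^r\ge2c_*$. Given this, the mean of their sum is at most $Cr\sqrt w\le\beta n/4$. So the sum is at most $\beta n/2$ with probability at least $c_*$, and then $t\le|\cC_0|\le t+\beta n$.
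\end{proof}

We can now finish the proof. By the conditional independence of $X$ and $|\cC_0|$, the two lemmas and \eqref{G},
$$\rP(|\cC|=n)\ge\frac2n\,\rP\big(\cG,\ t\le|\cC_0|\le t+\beta n\big)\ge2c_*\,n^{-3/2}\big(c-C\Lambda^{-1/2}\big).$$
The last factor is at least $c/2$ once $\Lambda_*$ is large enough. \qed

\end{document}
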